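\documentclass[11pt]{amsart}

\usepackage{a4wide,amsmath,amsfonts,amssymb,amsthm}
\usepackage[hyperfootnotes=false]{hyperref}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathbf{W}}
\DeclareMathOperator{\dist}{dist}

\title[Non-uniqueness for stochastic Volterra equations]{On the non-uniqueness of weak solutions\\ to non-degenerate stochastic Volterra equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  It is shown that uniform ellipticity does not imply uniqueness in law for one-dimensional stochastic Volterra equations. For the fractional kernel with any Hurst index $H\in(0,1)$ other than $1/2$, a bounded and uniformly positive diffusion coefficient, smooth in space at every time, is constructed for which the driftless equation has two weak solutions with different laws. The same happens for $H=1/2$ in dimension two. For general smooth kernels, uniqueness in law can fail even if the coefficient is time-homogeneous, uniformly continuous and uniformly positive.
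\end{abstract}

\maketitle

\noindent \textbf{Key words:} fractional kernel, homogenization, martingale problem, stochastic Volterra equation, uniform ellipticity, uniqueness in law.

\noindent \textbf{MSC 2020 Classification:} 60H20, 60H10, 60G22.

\section{Introduction}

We study uniqueness in law for stochastic Volterra equations (SVEs)
\begin{equation}\label{eq:intro}
  X_t=x_0(t)+\int_0^t K(s,t)\sigma(s,X_s)\dd B_s,\quad t\in[0,1],
\end{equation}
in $\R^d$, where the diffusion coefficient $\sigma$ is bounded and uniformly elliptic. For ordinary stochastic differential equations (SDEs), where $K=1$ and $x_0$ is constant, ellipticity largely replaces regularity. Uniqueness in law holds if $\sigma$ is continuous, if $d=1$ and $\sigma$ is merely measurable, and if $d=2$ and $\sigma$ is measurable and time-homogeneous, see \cite{Krylov1969} and \cite[Chapter~7]{Stroock1979}. Nadirashvili~\cite{Nadirashvili1997} proved that measurability is not sufficient for $d\geq3$, see also \cite{Safonov1999}.

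For SVEs with continuous coefficients, weak solutions were constructed by Abi Jaber, Cuchiero, Larsson and Pulido~\cite{AbiJaber2021} for convolution kernels. Pr\"omel and Scheffels~\cite{Promel2023} allowed for more general kernels and for coefficients that are continuous in space uniformly in time. Uniqueness in law is known for affine equations~\cite{AbiJaber2019}, in the H\"older range where pathwise uniqueness holds~\cite{Mytnik2015,Promel2025}, and for completely monotone kernels with non-degenerate and sufficiently regular coefficients~\cite{Hamaguchi2023}; see \cite{Han2026} for the related stochastic heat equation. The question has gained importance since pathwise uniqueness was found to fail for rough volatility models~\cite{Neuman2026,Huber2026,Xiong2026}. The classical scalar counterexamples to uniqueness in law \cite{Girsanov1962,Mueller2014} rely on a zero of $\sigma$. One might therefore hope that, as for SDEs, a non-degenerate scalar SVE always determines the law of its solution.

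We show that this is false. For the fractional kernel $K(s,t)=(t-s)^{H-1/2}$ with $H\in(0,1)$ the answer is complete:
\begin{center}
  \emph{uniform ellipticity implies uniqueness in law if and only if $H=1/2$ and $d=1$,}
\end{center}
see Theorem~\ref{thm:fractional}. The coefficients in our counterexamples are smooth in space at every time. The theorem includes time-inhomogeneous SDEs in the plane, for which we know of no earlier counterexample. Moreover, for general kernels even continuity does not help. In Theorem~\ref{thm:continuous} we give a scalar equation with a smooth kernel and a time-homogeneous, continuous, elliptic coefficient, which satisfies all assumptions of \cite{Promel2023} and has two solutions with different laws.

The overall strategy, iterated homogenization on a Cantor-type set, is due to Nadirashvili and Safonov. It requires a periodic coefficient whose effective variance amplifies a change of the variance on part of the period. No such amplifier exists for scalar SDEs, and our main task is to build one out of the memory of the kernel. For $H>1/2$ we use that a short burst of noise acts only with a delay, and for $H<1/2$ that its effect fades away. Two ingredients have known relatives. The multiscale test in Lemma~\ref{lem:test} is inspired by the singular transition probabilities of Fabes and Kenig~\cite{Fabes1981}. The comparison results in Section~\ref{sec:comparison} adapt the positivity arguments of \cite{AbiJaber2019,Alfonsi2025,Canadas2024} and the preservation of directional convexity from \cite{Cox1996}, see also \cite{Jourdain2023}.

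\medskip

\noindent\textbf{Organization of the paper:} Section~\ref{sec:criterion} reduces non-uniqueness to the existence of amplifiers. These are constructed for fractional kernels in Section~\ref{sec:fractional}. Continuous coefficients are treated in Section~\ref{sec:continuous}.

\section{Weak solutions and a criterion for non-uniqueness}\label{sec:criterion}

A \emph{weak solution} to \eqref{eq:intro} is a continuous adapted process $X$ together with a Brownian motion $B$, on some filtered probability space satisfying the usual conditions, such that \eqref{eq:intro} holds. For $H\in(0,1)$ we set $K_H(t):=t^{H-1/2}$ and consider
\begin{equation}\label{eq:SVE}
  X_t=\int_0^tK_H(t-s)\sigma(s,X_s)\dd B_s,\quad t\in[0,1].
\end{equation}
We write $\E_s$ and $\P_s$ for conditional expectation and probability given $\F_s$. The space $C_b^\infty$ consists of the bounded smooth functions all of whose derivatives are bounded.

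\begin{definition}
  Let $v$ be a bounded progressively measurable process with values in $[0,\infty)^d$, and let $g$ be an $\F_0$-measurable continuous function whose supremum on compact intervals is square integrable. The \textup{Volterra process} with \textup{variance} $v$ and \textup{initial curve} $g$ is
  \begin{equation*}
    X_t:=g(t)+\int_0^tK_H(t-s)\dd M_s,\quad\text{where}\quad M^i_t:=\int_0^t\sqrt{v^i_s}\dd B^i_s .
  \end{equation*}
  We also set $V_t:=\int_0^tv_s\dd s$.
\end{definition}

The restarted process $X_{s+\cdot}$ is a Volterra process with variance $v_{s+\cdot}$ and initial curve
\begin{equation*}
  g_s(t):=g(s+t)+\int_0^sK_H(s+t-r)\dd M_r .
\end{equation*}
For $c>0$ the process $X_{c\,\cdot}$ has variance $c^{2H}v_{c\,\cdot}$, so that $c^{-H}X_{c\,\cdot}$ has variance $v_{c\,\cdot}$. Equations with bounded, possibly random, uniformly Lipschitz coefficients have unique strong solutions by Picard iteration. Estimates for Volterra processes also hold conditionally on $\F_0$, since they can be applied under $\P(\,\cdot\,|\,F)$ for $F\in\F_0$. We collect three further standard facts.

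\begin{lemma}\label{lem:basic}
  \begin{enumerate}
    \item[(i)] Let $U\subset[s,u)$ be a Borel set and $0<u'-u\leq2\dist(u,U)$. The Lipschitz constant $G$ of $t\mapsto\int_UK_H(t-r)\dd M_r$ on $[u,u']$ satisfies
    \begin{equation*}
      \E_s[G^2]\leq C\int_U(u-r)^{2H-3}\,\E_s|v_r|\dd r .
    \end{equation*}
    \item[(ii)] Let $X,\tilde X$ be Volterra processes on $[0,\tau]$ driven by the same Brownian motion, with $|\sqrt{v}-\sqrt{\tilde v}|\leq C_0|X-\tilde X|+\delta$. Then, with $C=C(H,d,C_0,\tau)$,
    \begin{equation*}
      \sup_{t\leq\tau}\E|X_t-\tilde X_t|^2+\E|M_\tau-\tilde M_\tau|^2\leq C\Big(\delta^2+\sup_{t\leq\tau}\E|g(t)-\tilde g(t)|^2\Big).
    \end{equation*}
    \item[(iii)] For $\Lambda>0$, the set $\mathcal V_\Lambda$ of all laws of $(X,M,V)$ on $C([0,1];\R^{3d})$ with $g=0$ and $v^i\leq\Lambda$ is weakly compact.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i), apply It\^o's isometry to the bound $G\leq|f'(u)|+\int_u^{u'}|f''(t)|\dd t$, where $f$ is the function in question. Part (ii) follows from It\^o's isometry and Gr\"onwall's inequality with the integrable kernel $K_H^2$.

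  For (iii), the Burkholder--Davis--Gundy inequality gives
  \begin{equation}\label{eq:holder}
    \E|X_t-X_s|^p\leq C_p\Lambda^{p/2}|t-s|^{pH},\quad p\geq2,
  \end{equation}
  so $\mathcal V_\Lambda$ is tight. Under any limit law, $0\leq\dot V^i\leq\Lambda$ and $M$ is a martingale with $\langle M^i,M^j\rangle=\delta_{ij}V^i$. Hence $M$ has the required form on an extension of the space \cite[Theorem~3.4.2]{Karatzas1991}. By the stochastic Fubini theorem, the relation between $X$ and $M$ is equivalent to $\int_0^tX_s\dd s=\int_0^tK_H(t-s)M_s\dd s$, and this identity passes to the limit.
\end{proof}

Our coefficients are assembled from the following building blocks.

\begin{definition}\label{def:cell}
  A \textup{cell} $\pi$ of length $\tau$ is a partition of $[0,\tau)$ into finitely many intervals, called \textup{pieces}, some of which are marked as \textup{slots}. Every piece that is not a slot carries a function $\R^d\to[0,\infty)^d$ whose componentwise square root is in $C_b^\infty$. We denote this function by $a(t,\cdot)$ for $t$ in the piece. The cell is \textup{elliptic} if all components of $a$ are bounded away from zero.

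  Let $W\subset[0,\infty)$. A Volterra process \textup{runs $\pi$ with input in $W$} from time $s$ if, for $t\in[0,\tau)$, we have $v_{s+t}\in W^d$ when $t$ is in a slot, and $v_{s+t}=a(t,X_{s+t})$ otherwise.
\end{definition}

The \emph{rescaling} of $\pi$ by $h>0$ has length $h\tau$ and coefficient $a(t/h,x/h^H)$. A process $X$ runs it if and only if $h^{-H}X_{h\,\cdot}$ runs $\pi$, with input in the same set.

In the next definition, $\W=(W_-,W_+)$ and $\W'=(W'_-,W'_+)$ are pairs of closed subintervals of $[0,\infty)$ of positive length.

\begin{definition}\label{def:convert}
  We write $\W\to\W'$ if there is an elliptic cell $\pi$, with length $\tau$ and slots of total length at most $\tau/2$, that has the following property. For every $\Lambda>0$ there is a sequence $\epsilon_n\to0$ such that, for either sign,
  \begin{equation*}
    \E\bigg[\dist\bigg(\frac{\E_s[V^i_{s+n\tau}-V^i_s]}{n\tau},\,W'_\pm\bigg)\bigg]\leq\epsilon_n,\quad i=1,\dots,d,
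  \end{equation*}
  whenever a Volterra process with $g=0$ and $v^1,\dots,v^d\leq\Lambda$ runs $\pi$ with input in $W_\pm$ for $n$ consecutive periods from some time $s\geq0$.
\end{definition}

The relation $\W\to\W'$ remains true if $W'_\pm$ are enlarged. A cycle for this relation allows us to shrink the set on which two coefficients differ while keeping their solutions apart.

\begin{proposition}\label{prop:criterion}
  Let $\rho>1$. Suppose that $\W\to\W'\to\W$ and $\inf W_+>\rho\sup W_-$. Then there are $\Lambda>1$, a compact Lebesgue null set $\mathcal N\subset[0,1]$ and a Borel function $\sigma$ on $[0,1]\times\R^d$ such that:
  \begin{enumerate}
    \item[(i)] $\sigma(t,x)$ is a diagonal matrix with diagonal entries in $[\Lambda^{-1},\Lambda]$;
    \item[(ii)] $\sigma(t,\cdot)\in C_b^\infty$ for every $t$, and $t\mapsto\sigma(t,\cdot)$ is locally constant outside $\mathcal N$;
    \item[(iii)] the SVE~\eqref{eq:SVE} has weak solutions $X^-$ and $X^+$ whose first coordinates satisfy $\E[(X^{+,1}_1)^2]>\rho\,\E[(X^{-,1}_1)^2]$.
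  \end{enumerate}
\end{proposition}

\begin{proof}
  Set $\W^k:=\W$ for even $k$ and $\W^k:=\W'$ for odd $k$, so that $\W^{k+1}\to\W^k$. Choose $\Lambda$ such that $[\Lambda^{-1},\Lambda]$ meets all four intervals and contains all values of the coefficients of the two cells involved. Fix a metric for the weak topology on $\mathcal V_\Lambda$ and let $\epsilon>0$.

  We construct cells $\Pi_k$ of length $1$, starting with the cell $\Pi_0$ that consists of a single slot. Let $\mathcal L_k^\pm\subset\mathcal V_\Lambda$ be the set of laws of processes that run $\Pi_k$ with input in $W^k_\pm$. It is non-empty, since a constant input gives an equation with Lipschitz coefficients.

  Given $\Pi_k$, let $\Pi_{k,n}$ be obtained by filling each slot with $n$ equal rescaled copies of the cell that realizes $\W^{k+1}\to\W^k$. Let $P_n\in\mathcal V_\Lambda$ be the law of a process running $\Pi_{k,n}$ with input in $W_\pm^{k+1}$. We claim that every limit point $P$ of $(P_n)$ lies in $\mathcal L_k^\pm$.

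  On a piece of $\Pi_k$ that is not a slot, the identity $V_t-V_s=\int_s^ta(r,X_r)\dd r$ is a closed condition, so it holds under $P$. Next, let $s<t$ belong to a slot of $\Pi_k$, and let $Z$ be a continuous $[0,1]$-valued functional of the path up to time $s$. The number of full copies contained in $[s,t]$ tends to infinity, and they cover $[s,t]$ up to a set of length $O(1/n)$. Thus scaling and Definition~\ref{def:convert} give
  \begin{equation*}
    \E^P[Z(V^i_t-V^i_s)]\geq(t-s)\,\E^P[Z]\inf W^k_\pm .
  \end{equation*}
  Hence $V^i_t-t\inf W^k_\pm$ is a submartingale on the slot. As it is continuous and of finite variation, it is non-decreasing. The same argument applies to $t\sup W^k_\pm-V^i_t$ if the supremum is finite. This proves the claim.

  By the claim and Lemma~\ref{lem:basic}~(iii), we can take $\Pi_{k+1}:=\Pi_{k,n}$ with $n$ so large that, for both signs, every element of $\mathcal L^\pm_{k+1}$ is within distance $\epsilon2^{-k-1}$ of $\mathcal L_k^\pm$.

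  The slots of $\Pi_k$ have total length at most $2^{-k}$, and the coefficient outside them is never changed again. In the limit we obtain a coefficient $a(t,\cdot)$ for almost every $t$. Let $\sigma:=\operatorname{diag}(\sqrt{a^1},\dots,\sqrt{a^d})$ at these times, and let $\sigma$ be the identity matrix otherwise. Then (i) and (ii) hold, with $\mathcal N$ the complement of the union of the interiors of all non-slot pieces.

  Finally, let $P^\pm$ be a limit point of a sequence $P_k^\pm\in\mathcal L_k^\pm$. Under $P^\pm$ we have $\dot V_t=a(t,X_t)$ on every non-slot piece, and hence almost everywhere. Since $V$ is Lipschitz continuous, $P^\pm$ yields a weak solution to \eqref{eq:SVE}. Moreover, $P^\pm$ is within distance $\epsilon$ of $\mathcal L_0^\pm$. By \eqref{eq:holder}, the map $P\mapsto2H\,\E^P[(X^1_1)^2]$ is continuous on the compact set $\mathcal V_\Lambda$. It is at most $\sup W_-$ on $\mathcal L_0^-$ and at least $\inf W_+$ on $\mathcal L_0^+$. Thus (iii) holds if $\epsilon$ is small enough.
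\end{proof}

\section{Non-uniqueness for fractional kernels}\label{sec:fractional}

We can now state our main result.

\begin{theorem}\label{thm:fractional}
  Let $H\in(0,1)$ and $d\in\N$ with $(H,d)\neq(\frac12,1)$, and let $\rho>1$. Then there is a coefficient $\sigma$ with the properties \textup{(i)--(iii)} of Proposition~\ref{prop:criterion}. In particular, $\sigma$ is bounded, uniformly elliptic and smooth in space at every time, and uniqueness in law fails for the SVE~\eqref{eq:SVE}.
\end{theorem}

\begin{remark}
  For $(H,d)=(\frac12,1)$, uniqueness in law holds for every Borel function $\sigma(t,x)$ that is bounded and bounded away from zero, see \cite[Exercise~7.3.3]{Stroock1979}. So the exception in Theorem~\ref{thm:fractional} is necessary. We make no claim about time-homogeneous coefficients in \eqref{eq:SVE}, or about $H\geq1$.
\end{remark}

\begin{remark}
  Taking constant inputs in the proof of Proposition~\ref{prop:criterion} shows that $X^\pm$ are limits in law of strong solutions to equations with Lipschitz coefficients $\sigma_k^\pm$. These are elliptic uniformly in $k$, and they equal $\sigma$ outside a set of times of measure at most $2^{-k}$. Hence the outcome of Skorokhod's approximation method, as used in \cite{Promel2023}, can depend on the chosen approximation.
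\end{remark}

Since independent coordinates can be added, it suffices to treat $d=1$ for $H\neq\frac12$ and $d=2$ for $H=\frac12$. Theorem~\ref{thm:fractional} then follows from Proposition~\ref{prop:criterion} together with Proposition~\ref{prop:smooth} (for $H\geq\frac12$) and Proposition~\ref{prop:rough} (for $H<\frac12$).

\subsection{The case $H\geq1/2$}

We first construct a cell after which the current position of the process reveals the input with high probability.

\begin{lemma}\label{lem:test}
  Let $H\in[\frac12,1)$, $d=1$ and $0<\lambda_-<\lambda_+$. For all sufficiently small $\delta>0$ and all $\epsilon\in(0,1)$ there are a cell of length $\tau\leq\epsilon$ and a function $\psi\in C_b^\infty$ with values in $[0,1]$ such that:
  \begin{enumerate}
    \item[(i)] on every non-slot piece, either $a\equiv0$ or $\lambda_-\leq a\leq\lambda_+$;
    \item[(ii)] if a Volterra process with an $\epsilon^{-1}$-Lipschitz initial curve runs the cell from time $0$ with input in $W_\pm:=[\lambda_\pm-\delta,\lambda_\pm+\delta]$, then $\P\big(\psi(X_\tau)=\frac{1\pm1}{2}\big)\geq1-\epsilon$.
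  \end{enumerate}
\end{lemma}

\begin{proof}
  \emph{Step 1: a weak signal.} Let $a_*(x):=\frac12(\lambda_++\lambda_-)+\frac12(\lambda_+-\lambda_-)\cos x$. Consider the cell with $a=a_*$ on $[0,\theta)$, $a=0$ on $[\theta,1)$ and the slot $[1,2)$. For a constant initial curve $y$ and a constant input $\lambda$, the slot adds an independent Gaussian variable of variance $\lambda/(2H)$ to $X_2$. Hence
  \begin{equation*}
    \E[\cos X_2]=e^{-\lambda/(4H)}u(y),\quad\text{where}\quad u(y):=\E\Big[\cos\Big(y+\int_0^\theta K_H(2-r)\dd M_r\Big)\Big].
  \end{equation*}
  The function $u$ is continuous and $2\pi$-periodic. By It\^o's formula,
  \begin{equation*}
    u(y)=\cos y-\tfrac12\theta K_H(2)^2a_*(y)\cos y+o(\theta)
  \end{equation*}
  uniformly in $y$. We can therefore fix $\theta$ such that the mean $\bar u$ of $u$ over a period is non-zero.

  Put two more pieces of length $S$ in front, the first with $a=\lambda_-$ and the second with $a=0$. Call the resulting cell $\pi_0$ and its length $\tau_0$. Start from a constant curve $x$. Then $g_{2S}(0)$ is Gaussian with variance of order $S^{2H}$, while $\E|g_{2S}(t)-g_{2S}(0)|^2\leq CS^{2H-2}$ for $t\leq2$. By Lemma~\ref{lem:basic}~(ii), $\E[\cos X_{\tau_0}]\to e^{-\lambda/(4H)}\bar u$ as $S\to\infty$, uniformly in $x$. The limits for $\lambda=\lambda_\pm$ differ. So we can fix $S$ and a function $\varphi=c_1+c_2\cos$ such that $\pm\E[\varphi(X_{\tau_0})]\geq5$ for the input $\lambda_\pm$ and all $x$. Using Lemma~\ref{lem:basic}~(ii) again, for small $\delta$ every process running $\pi_0$ with input in $W_\pm$ satisfies
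  \begin{equation}\label{eq:signal}
    \pm\E_0[\varphi(X_{\tau_0})]\geq4\quad\text{on the event}\quad\Big\{\sup_{t\leq\tau_0}|g(t)-g(0)|\leq\delta\Big\}.
  \end{equation}

  \emph{Step 2: repetition at separated scales.} Fix $n\geq3\|\varphi\|_\infty^2/\epsilon$. For $k=1,\dots,n$ in turn, take a piece of length $\sqrt{h_k}$ with $a=0$, followed by $\pi_0$ rescaled by $h_k$. Let $[s_k,t_k)$ be the interval occupied by this copy of $\pi_0$. Set $\tau:=t_n$ and $\varphi_k(x):=\varphi(h_k^{-H}x)$.

  By Lemma~\ref{lem:basic}~(i), the oscillation of $h_k^{-H}g_{s_k}$ on $[0,h_k\tau_0]$ has $L^2$-norm at most $C(\epsilon^{-1}h_k^{1-H}+h_k^{(1-H)/2})$. If all $h_k$ are small, then $\tau\leq\epsilon$, and \eqref{eq:signal} shows that with probability at least $1-\epsilon/3$
  \begin{equation*}
    \pm\E_{s_k}[\varphi_k(X_{t_k})]\geq4\quad\text{for all }k.
  \end{equation*}
  By orthogonality and Chebyshev's inequality, with probability at least $1-\epsilon/3$
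  \begin{equation*}
    \bigg|\frac1n\sum_{k=1}^n\big(\varphi_k(X_{t_k})-\E_{s_k}[\varphi_k(X_{t_k})]\big)\bigg|\leq1 .
  \end{equation*}
  Finally, $\|X_\tau-X_{t_k}\|_{L^2}\leq C(\tau-t_k)^H+\epsilon^{-1}(\tau-t_k)$, and $\tau-t_k$ depends only on $h_{k+1},\dots,h_n$. Choose $h_1,h_2,\dots$ successively, each sufficiently small given the previous ones. Then $|\varphi_k(X_\tau)-\varphi_k(X_{t_k})|\leq1$ for all $k$, with probability at least $1-\epsilon/3$.

  On the intersection of the three events, $\pm\frac1n\sum_k\varphi_k(X_\tau)\geq2$. It remains to take $\psi:=\zeta\circ\big(\frac1n\sum_k\varphi_k\big)$, where $\zeta\colon\R\to[0,1]$ is smooth, vanishes on $(-\infty,-1]$ and equals $1$ on $[1,\infty)$.
\end{proof}

\begin{proposition}\label{prop:smooth}
  Let either $H\in(\frac12,1)$ and $d=1$, or $H=\frac12$ and $d=2$. For every $\rho>1$ there is a pair $\W$ with $\W\to\W$ and $\inf W_+>\rho\sup W_-$.
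\end{proposition}

\begin{proof}
  Let $\lambda_-:=1$ and $\lambda_+:=2\rho$, and take $W_\pm$ from Lemma~\ref{lem:test} with $\delta<1/4$. For $\epsilon\leq1/4$, take the cell from that lemma, which we call the test cell, and set $\Psi:=\lambda_-+(\lambda_+-\lambda_-)\psi$.

  (a) Let $H>\frac12$ and $t_*:=\frac12+\tau$. For $\theta,\kappa\in(0,1/4)$ we define a cell of length $1$. It contains the test cell on $[\frac12,t_*)$ and has $a=\theta^{-1}\Psi$ on $[t_*,t_*+\theta)$. At all remaining times, and on those pieces of the test cell where $a\equiv0$, we set $a=\kappa$. This cell is elliptic. Below, $C$ is independent of $\epsilon,\theta,\kappa,\Lambda$, and $C_\epsilon$ is independent of $\theta,\kappa,\Lambda$. Note that each run of the cell adds at most $C$ to $V$.

  Let $X$ be as in Definition~\ref{def:convert}, and let $s_j:=s+j-1$ be the start of the $j$-th run. Let $F_j$ be the event that $g_{s_j}$ is $\epsilon^{-1}$-Lipschitz on $[\frac12,1]$. We apply Lemma~\ref{lem:basic}~(i) separately to the noise before and after time $s$. Since $\sum_kk^{2H-3}<\infty$, this gives
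  \begin{equation*}
    \P_s(F_j^c)\leq C\epsilon^2(1+R_j),\quad\text{where }R_j\geq0\text{ and }\E[R_j]\leq C\Lambda j^{2H-2}.
  \end{equation*}
  On $F_j$, compare $X$ up to time $s_j+t_*$ with the process that has the same variance in the slots and $0$ in place of $\kappa$. Lemma~\ref{lem:basic}~(ii) and Lemma~\ref{lem:test} yield
  \begin{equation*}
    \E_{s_j}|\Psi(X_{s_j+t_*})-\lambda_\pm|\leq C\epsilon+C_\epsilon\sqrt\kappa .
  \end{equation*}
  Moreover, for $t\in[t_*,t_*+\theta]$ we have on $F_j$
  \begin{equation*}
    \E_{s_j}|X_{s_j+t}-X_{s_j+t_*}|^2\leq C(\epsilon^{-2}\theta^2+\theta^{2H}+\theta^{2H-1}).
  \end{equation*}
  The times outside $[t_*,t_*+\theta)$ add at most $C\epsilon+\kappa$ to $V$. Altogether,
  \begin{equation*}
    \big|\E_s[V_{s_j+1}-V_{s_j}]-\lambda_\pm\big|\leq C\epsilon+C_\epsilon\big(\sqrt\kappa+\theta^{H-1/2}\big)+CR_j .
  \end{equation*}
  Choose first $\epsilon$, and then $\theta$ and $\kappa$, such that the right-hand side is at most $\delta+CR_j$. Since $\frac1n\sum_{j\leq n}\E[R_j]\to0$, we obtain $\W\to\W$.

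  (b) Let $H=\frac12$ and $d=2$. On $[0,\frac12)$, apply the test cell to the first coordinate, and follow it by a piece of length $\frac14$ with $a^2(t,x)=4\Psi(x^1)$. On $[\frac12,1)$, do the same with the coordinates interchanged. All unspecified or vanishing components of $a$ are set equal to $\kappa$. Here all curves $g_s$ are constant, and the tested coordinate has variance $\kappa$ while it is being read. As in (a), for each run and each coordinate the conditional mean of the increment of $V^i$ differs from $\lambda_\pm$ by at most $C\epsilon+C_\epsilon\sqrt\kappa$. This can be made smaller than $\delta$.
\end{proof}

\subsection{Comparison results for $H<1/2$}\label{sec:comparison}

For the rest of Section~\ref{sec:fractional}, let $H<\frac12$ and $d=1$. A short and strong burst of noise now destroys the position from which it is supposed to read, so a different amplifier is needed. Its analysis rests on two comparison results and on the inversion formula
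\begin{equation}\label{eq:inversion}
  M_\tau=c_H\int_0^\tau(\tau-t)^{-H-1/2}(X_t-g(t))\dd t,\quad c_H>0,
\end{equation}
which follows from the stochastic Fubini theorem.

Both comparison results are proved by discretizing an equation of the form
\begin{equation}\label{eq:S}
  S_t=y_t+\int_0^tK_H(t-s)\varsigma(s,S_s)\dd B_s,\quad t\in[0,\tau].
\end{equation}
Here $y$ is adapted and c\`adl\`ag with $\E[\sup_ty_t^2]<\infty$, and $\varsigma$ is bounded, progressively measurable and uniformly Lipschitz continuous in space. Let $\varsigma_n$ satisfy the same bounds and agree with $\varsigma$ outside a deterministic set of times whose measure tends to zero. Set $\Delta:=\tau/n$, $t_i:=i\Delta$, $I_i:=[t_i,t_{i+1})$ and $k_i:=K_H(t_{i+1})$. For $s<t$ with $s\in I_j$ and $t\in I_i$, let $K^n(s,t):=k_{i-j}$. We define
\begin{equation*}
  S^n_t=y_{t_i}+\int_0^tK^n(s,t)\varsigma_n(s,S^n_s)\dd B_s,\quad t\in I_i .
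\end{equation*}
On each $I_i$ this is the SDE $\mathrm dS^n_t=k_0\varsigma_n(t,S^n_t)\dd B_t$. We have $K_H(t-s+2\Delta)\leq K^n(s,t)\leq K_H(t-s)$. Thus $e_n(t):=\E|S^n_t-S_t|^2$ satisfies $e_n\leq r_n+C\,K_H^2*e_n$ with $r_n\to0$ in $L^1([0,\tau])$. Multiplying by $e^{-ct}$ for large $c$ and integrating, we obtain
\begin{equation}\label{eq:convergence}
  S^n\to S\quad\text{in }L^2(\Omega\times[0,\tau]).
\end{equation}

The sequence $(k_i)$ is positive and log-convex. By Kaluza's theorem~\cite{Kaluza1928}, the numbers $p_j$ defined by $k_i=\sum_{j=1}^ip_jk_{i-j}$, $i\geq1$, are therefore non-negative. Since $(k_i)$ is decreasing, also $\sum_jp_j\leq1$. Let $\xi_i$ be the left limit of $S^n$ at $t_{i+1}$, and let $z_i:=\int_{I_i}\varsigma_n(s,S^n_s)\dd B_s$. Inverting the relations $\xi_i-y_{t_i}=\sum_{j\leq i}k_{i-j}z_j$ gives
\begin{equation}\label{eq:recursion}
  S^n_{t_i}=\xi_i-k_0z_i=y_{t_i}+\sum_{j=1}^ip_j(\xi_{i-j}-y_{t_{i-j}}).
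\end{equation}

\begin{lemma}\label{lem:positive}
  Let $y$ be as above and of the form $y=y^0+cK_H(\tau+\cdot)$, where $y^0$ is non-negative and non-decreasing, and $c\geq0$ is $\F_0$-measurable. Suppose that $D_t=y_t+\int_0^tK_H(t-s)\vartheta_s\dd B_s$, where $\vartheta$ is bounded and progressively measurable with $|\vartheta|\leq C|D|$. Then $D\geq0$ almost everywhere on $\Omega\times[0,\tau]$.
\end{lemma}

\begin{proof}
  The process $D$ solves \eqref{eq:S} with $\varsigma(t,x):=(\vartheta_t\wedge C|x|)\vee(-C|x|)$. Take $\varsigma_n=\varsigma$. We have $y_{t_i}\geq\sum_{j=1}^ip_jy_{t_{i-j}}$. Indeed, for $y^0$ this follows from $\sum_jp_j\leq1$, and for $K_H(\tau+t_i)=k_{n+i-1}$ from the definition of $(p_j)$. A solution to an SDE whose Lipschitz coefficient vanishes at zero does not change sign. So \eqref{eq:recursion} and induction give $S^n\geq0$, and we conclude by \eqref{eq:convergence}.
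\end{proof}

\begin{lemma}\label{lem:convex}
  Let $f\colon[0,\tau]\times\R\to[0,\infty)$ be piecewise constant in time with $\sqrt{f(t,\cdot)}\in C_b^\infty$. Let $X$ and $Y$ be Volterra processes with the same initial curve and with variances $v_t$ and $f(t,Y_t)$, respectively. If $v_t\leq f(t,X_t)$, then
  \begin{equation*}
    \E_0\int_0^\tau v_t\dd t\leq\E_0\int_0^\tau f(t,Y_t)\dd t .
  \end{equation*}
  If $v_t\geq f(t,X_t)$, then the reverse inequality holds.
\end{lemma}

\begin{proof}
  Let $r_t:=\sqrt{v_t}-\sqrt{f(t,X_t)}$. Then $X$ solves \eqref{eq:S} with $y=g$ and $\varsigma(t,x):=(\sqrt{f(t,x)}+r_t)^+$. On $I_i$ we take $\varsigma_n(t,x):=(\sqrt{f(t_i,x)}+r_t)^+$. The process $Y$ corresponds to $r=0$. By \eqref{eq:convergence} and It\^o's isometry, it suffices to compare the values of $\E_0[(\sum_iz_i)^2]$ for the two schemes. By \eqref{eq:recursion},
  \begin{equation*}
    \Big(\sum_{i<n}z_i\Big)^2=\Big(\sum_{i<n}c_i(\xi_i-g(t_i))\Big)^2=:U_n(\xi_0,\dots,\xi_{n-1}),\qquad c_i:=\frac1{k_0}\Big(1-\sum_{j=1}^{n-1-i}p_j\Big)\geq0 .
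  \end{equation*}
  Let $\mathcal C$ be the class of smooth functions whose partial derivatives of order at least two are bounded, and whose second-order partial derivatives, including the mixed ones, are non-negative. For fixed $g$ we have $U_n\in\mathcal C$.

  Let $(P^i_t)$ be the semigroup of $\mathrm dS=k_0\sqrt{f(t_i,S)}\dd B$, acting on the last variable $x$ of a function $U\in\mathcal C$. We claim that $P^i_tU\in\mathcal C$. Smoothness and the bounds follow from $P^i_tU=U+\frac12k_0^2\int_0^tP^i_s(f\partial_x^2U)\dd s$. Derivatives in the other variables commute with $P_t^i$. Mixed derivatives involving $x$ remain non-negative because the flow of the SDE is increasing. Finally, $w:=\partial_x^2P^i_tU$ is a bounded solution to $\partial_tw=\frac12k_0^2\partial_x^2(fw)$ with $w(0)\geq0$, so $w\geq0$ by the Feynman--Kac formula.

  Define backwards
  \begin{equation*}
    U_i(\xi_0,\dots,\xi_{i-1}):=(P^i_\Delta U_{i+1})(\xi_0,\dots,\xi_{i-1},S^n_{t_i}),
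  \end{equation*}
  where $S^n_{t_i}$ stands for the right-hand side of \eqref{eq:recursion}. This is an affine function of $\xi_0,\dots,\xi_{i-1}$ with non-negative coefficients, so $U_i\in\mathcal C$. By It\^o's formula, the process $(P^i_{t_{i+1}-t}U_{i+1})(\xi_0,\dots,\xi_{i-1},S^n_t)$, $t\in I_i$, is the sum of a martingale and a drift with density
  \begin{equation*}
    \tfrac12k_0^2\big(\varsigma_n(t,S^n_t)^2-f(t_i,S^n_t)\big)\,\partial_x^2P^i_{t_{i+1}-t}U_{i+1}.
  \end{equation*}
  Hence $\E_0[U_n(\xi)]\leq U_0$ if $r\leq0$, and $\E_0[U_n(\xi)]\geq U_0$ if $r\geq0$, with equality for $r=0$.
\end{proof}

For a cell $\pi$ of length $\tau$, let $m_\pi(\lambda):=\tau^{-1}\E[V_\tau]$ be the mean variance of the process that runs $\pi$ with zero initial curve and constant input $\lambda$. We call $\pi$ \emph{$\ell$-periodic} if $a(t,\cdot)$ has period $\ell$ for all $t$, and we set
\begin{equation*}
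  \W(\lambda_-,\lambda_+):=\big([0,\lambda_-],[\lambda_+,\infty)\big).
\end{equation*}
The next lemma shows that the two numbers $m_\pi(\lambda_\pm)$ are all we need to know about a long periodic cell.

\begin{lemma}\label{lem:repeat}
  There is $\eta_0\in(0,\frac12)$, depending only on $H$, with the following property. Let $\lambda_\pm>0$, and let $\pi$ be an elliptic $\ell$-periodic cell of length $\tau$ such that
  \begin{equation}\label{eq:long}
    \ell^2\tau^{-2H}\leq\eta_0\min\{m_\pi(\lambda_-),m_\pi(\lambda_+)\}.
  \end{equation}
  Then $\W(\lambda_-,\lambda_+)\to\W\big(6\eta\,m_\pi(\lambda_-),\tfrac16\eta\,m_\pi(\lambda_+)\big)$ for every $\eta\in(0,\eta_0]$.
\end{lemma}

\begin{proof}
  By rescaling, we may assume $\tau=1$. Fix a sign and write $m:=m_\pi(\lambda_\pm)$. Let $f$ equal $\lambda_\pm$ in the slots and $a$ elsewhere. Constants $C$ depend only on $H$.

  \emph{Step 1: dependence on the initial curve.} Let $Y$ and $Y^0$ have variances $f(t,Y_t)$ and $f(t,Y^0_t)$, the same Brownian motion, and initial curves $g$ and $0$. Suppose that $g$ has a square integrable Lipschitz constant $G$. We claim that the associated martingales satisfy
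  \begin{equation}\label{eq:curve}
    |M_1-M_1^0|\leq C(\ell+G).
  \end{equation}
  By periodicity we may assume $0\leq g(0)<\ell$. Let $c:=G/|K_H'(2)|$, and let $\Gamma$ be the smallest element of $\ell\Z$ with $\Gamma\geq\ell+c$. Then both functions $\Gamma+g-cK_H(1+\cdot)$ and $\Gamma-g-cK_H(1+\cdot)$ are non-negative and non-decreasing. Since $f(t,Y^0_t+\Gamma)=f(t,Y^0_t-\Gamma)=f(t,Y^0_t)$, Lemma~\ref{lem:positive} applies to $\Gamma+(Y-Y^0)$ and to $\Gamma-(Y-Y^0)$. Thus $|Y-Y^0|\leq\Gamma$, and \eqref{eq:curve} follows from \eqref{eq:inversion}.

  \emph{Step 2: repetition.} We use the cell of length $1/\eta$ that consists of a piece with $a=\kappa>0$ followed by $\pi$. Let $X$ be as in Definition~\ref{def:convert}. The $j$-th copy of $\pi$ starts at $s_j:=s+j/\eta-1$. Set $q_j:=\E_s[V_{s_j+1}-V_{s_j}]$.

  The curve $g_{s_j}$ is the sum of three parts, generated by the noise before time $s$, in the earlier copies of $\pi$, and in the pieces with $a=\kappa$. By Lemma~\ref{lem:basic}~(i), the sum of the first two parts has a Lipschitz constant $G_j$ on $[0,1]$ with
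  \begin{equation*}
    \E_s[G_j^2]\leq R_j+C\eta^2\sum_{i<j}(j-i)^{2H-3}q_i,\qquad R_j\geq0,\quad\E[R_j]\leq C\Lambda j^{2H-2}.
  \end{equation*}
  The increments of the third part on $[0,1]$ have conditional second moments at most $C\kappa$.

  Let $\tilde q_j$ be the analogue of $q_j$ for the process that starts at time $s_j$ from the curve $g_{s_j}$ and has the constant input $\lambda_\pm$. By Lemma~\ref{lem:convex}, $q_j\leq\tilde q_j$ for the sign $-$, and $q_j\geq\tilde q_j$ for the sign $+$. We freeze the third part of the curve at its initial value using Lemma~\ref{lem:basic}~(ii), and then apply \eqref{eq:curve}. This gives
  \begin{equation*}
    \mathcal E_j:=\big(\sqrt{\tilde q_j}-\sqrt m\big)^2\leq C\big(\ell^2+\E_s[G_j^2]\big)+C_\pi\kappa,
  \end{equation*}
  where $C_\pi$ depends also on the cell. Denote averages over $j=1,\dots,n$ by a bar. If $\eta_0$ is small in terms of $H$, and $\kappa$ is small in terms of $\pi$ and $\lambda_\pm$, then \eqref{eq:long} yields $\bar{\mathcal E}\leq\frac14(m+\bar q)+C\bar R$. Since $\frac12m-\mathcal E_j\leq\tilde q_j\leq2m+2\mathcal E_j$, we obtain
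  \begin{equation*}
    \bar q\leq5m+C\bar R\quad\text{for the sign }-,\qquad\bar q\geq\tfrac15m-C\bar R\quad\text{for the sign }+.
  \end{equation*}
  The conditional mean variance over the $n$ periods equals $\eta\bar q+(1-\eta)\kappa$. As $\E[\bar R]\to0$, the assertion follows if also $\kappa\leq\eta\,m_\pi(\lambda_-)$.
\end{proof}

\subsection{The case $H<1/2$}

We construct two cells. The first increases the ratio between the high and the low variance, but makes both very small. The second restores their size and loses only a fixed factor in the ratio. Both use the following fact: if the coefficient is very large outside a periodic family of intervals, then the mean variance is finite and essentially proportional to the variance inside these intervals.

\begin{lemma}\label{lem:saturation}
  Let $e\geq0$ be an $\ell$-periodic function with $\sqrt e\in C_b^\infty$ that vanishes near $\ell\Z$. Let $Q_A(\lambda,\tau):=\tau^{-1}\E[V_\tau]$ for the Volterra process with zero initial curve and variance $\lambda+Ae(X_t)$. Then there is a function $\gamma_e\colon(0,\infty)\to[1,\infty)$ such that
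  \begin{equation*}
    Q_A(\lambda,\tau)\uparrow Q_\infty(\lambda,\tau):=\lambda\,\gamma_e\big(\lambda^{1/(2H)}\tau\big)\quad\text{as }A\uparrow\infty,\qquad\lambda,\tau>0.
  \end{equation*}
\end{lemma}

\begin{proof}
  Monotonicity in $A$ follows from Lemma~\ref{lem:convex}, and scaling time gives $Q_A(\lambda,\tau)=\lambda Q_{A/\lambda}(1,\lambda^{1/(2H)}\tau)$. It remains to bound $Q_A(1,\tau)$ uniformly in $A$.

  Let $e=0$ on $[-r,r]+\ell\Z$, where $0<r<\ell$, and set $Z_t:=\int_0^tK_H(t-s)\dd B_s$. Let $\hat Z$ be the piecewise constant process that starts at $0$ and is reset to the current value of $Z$ whenever $|Z-\hat Z|$ reaches $r$. Let $N_t$ be the number of resets up to time $t$. Since $Z$ has a H\"older norm with finite moments of all orders, $\E[N_\tau^2]<\infty$. Consider
  \begin{equation*}
    D^\pm_t:=\ell N_t\pm(X_t-Z_t+\hat Z_t)=\ell N_t\pm\hat Z_t\pm\int_0^tK_H(t-s)\big(\sqrt{1+Ae(X_s)}-1\big)\dd B_s .
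  \end{equation*}
  The processes $\ell N\pm\hat Z$ are non-negative and non-decreasing. The Lipschitz function $\sqrt{1+Ae}-1$ vanishes at $X\mp D^\pm=Z-\hat Z\mp\ell N$, so the integrand is bounded by a multiple of $|D^\pm|$. Lemma~\ref{lem:positive} gives $D^\pm\geq0$, and hence $|X|\leq\ell N_\tau+r$ on $[0,\tau]$. This bound does not depend on $A$, and \eqref{eq:inversion} yields the desired bound on $\E[V_\tau]=\E[M_\tau^2]$.
\end{proof}

For $L\geq16$, fix an $L$-periodic function $b_L\geq0$ with $\sqrt{b_L}\in C_b^\infty$ such that $b_L(x)=0$ if $\dist(x,L\Z)\leq1$, and $b_L(x)=L^2$ if $\dist(x,L\Z)\geq2$. The \emph{burst} is the cell of length $2$ with the slot $[0,1)$ and $a=b_L$ on $[1,2)$. Let $\beta_L(x,\lambda):=\E[V_2]$ for the process that runs the burst with constant initial curve $x$ and constant input $\lambda$. The function $\beta_L(\cdot,\lambda)$ is $L$-periodic, bounded below by $\lambda$, and Lipschitz continuous by Lemma~\ref{lem:basic}~(ii). Near $L\Z$ it responds superlinearly to the input.

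\begin{lemma}\label{lem:burst}
  There is $c_0>0$, depending only on $H$, such that for all $L\geq16$:
  \begin{enumerate}
    \item[(i)] $\beta_L(x,1)\geq c_0L$ for all $x\in\R$, and $\gamma_{b_L}(\tau)\geq c_0L/4$ for all $\tau\geq2$;
    \item[(ii)] if $\lambda>0$ is sufficiently small, then $\beta_L(x,\lambda)\leq2\lambda$ whenever $\dist(x,L\Z)\leq\frac12$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i) Let $X$ run the burst with input $1$ and an arbitrary initial curve. Let $\phi$ be the $L$-periodic extension of $x(L-x)$ from $[0,L]$. Then $\phi(x)+x^2$ is convex and $b_L\geq\phi-2L$. Moreover, $\phi(x)\geq3L$ if $\dist(x,L\Z)\geq4$. For $t\in[1,2]$ and $\xi_t:=\E_1[X_t]$, Jensen's inequality gives
  \begin{equation*}
    \E_1\big[b_L(X_t)+(X_t-\xi_t)^2\big]\geq(\phi(\xi_t)-2L)^+\geq L\,\mathbf 1_{\{\dist(\xi_t,L\Z)\geq4\}} .
  \end{equation*}
  Given $\F_0$, the variable $\xi_t$ is Gaussian with variance between $K_H(2)^2$ and $1/(2H)$. At least half of every interval of length $16$ has distance at least $4$ from $L\Z$. So the event on the right has probability at least $c(H)>0$. Since $\int_1^2\E[(X_t-\xi_t)^2]\dd t\leq\frac1{2H}\E[V_2]$, integrating over $t$ yields $\E[V_2]\geq c_0L$. This proves the first bound.

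  For the second, repeat the burst with input $1$ throughout $[0,\tau]$. The resulting variance is at most $1+b_L(X_t)$. By Lemma~\ref{lem:convex}, $\gamma_{b_L}(\tau)\geq Q_1(1,\tau)\geq\tau^{-1}\lfloor\tau/2\rfloor c_0L\geq c_0L/4$.

  (ii) Let $Z_t:=\int_0^{t\wedge1}K_H(t-s)\dd B_s$. Until it leaves $[x-\frac12,x+\frac12]$, the process equals $x+\sqrt\lambda Z$ and $b_L(X_t)=0$. Therefore
  \begin{equation*}
    \beta_L(x,\lambda)\leq\lambda+\|b_L\|_\infty\,\P\Big(\sqrt\lambda\sup_{t\leq2}|Z_t|\geq\tfrac12\Big)\leq\lambda+C_L\lambda^2 .\qedhere
  \end{equation*}
\end{proof}

The next lemma is the step that has no analogue for $H=\frac12$. The displacement caused by a short burst fades away, so that many successive bursts start from nearly the same position.

\begin{lemma}\label{lem:averaging}
  Let $e\geq0$ be $L$-periodic with $\sqrt e\in C_b^\infty$, let $A,\tau>0$, and let either
  \begin{equation*}
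    \textup{(a)}\ \ f_\lambda:=\tfrac12\lambda+Ae\qquad\text{or}\qquad\textup{(b)}\ \ f_\lambda:=\beta_L(\cdot,\lambda)+Ae .
  \end{equation*}
  There are $L$-periodic cells $\pi_n$ of length $\tau$ and numbers $\alpha_n>0$, with $\alpha_n=1$ in case \textup{(a)}, such that the following holds for every $\lambda>0$. The sequence $m_{\pi_n}(\alpha_n\lambda)$ is bounded, and each of its limit points equals $\tau^{-1}\E[V_\tau]$ for a Volterra process $X$ with zero initial curve and variance $f_\lambda(X_t)$.
\end{lemma}

\begin{proof}
  Divide $[0,\tau)$ into $n$ intervals of length $\Delta:=\tau/n$. In case (a), the first half of each interval is a slot, and $a=2Ae$ on the second half. In case (b), set
  \begin{equation*}
    h:=\Delta^{1/(1-2H)}=o(\Delta)\quad\text{and}\quad\alpha_n:=h^{-2H},
  \end{equation*}
  and assume $4h\leq\Delta$. Each interval ends with a slot of length $h$, followed by a piece of length $h$ with $a=\alpha_nb_L$. We refer to these two pieces as a burst. Elsewhere, $a=Ae$.

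  Let $X^n$ run $\pi_n$ with zero initial curve and input $\alpha_n\lambda$. As $h\alpha_n=\Delta$ in case (b), in both cases each interval adds at most $C\Delta$ to $V^n$. We claim that
  \begin{equation}\label{eq:average}
    V^n_t-\int_0^tf_\lambda(X^n_s)\dd s\to0\quad\text{in }L^1(\Omega),\quad t\in[0,\tau].
  \end{equation}
  In case (a) this follows from \eqref{eq:holder}. In case (b), let $u_j$ be the left endpoint of the $j$-th interval and $s_j$ the start of its burst. Set $\tilde X_t:=\int_0^{t\wedge s_j}K_H(t-r)\dd M^n_r$. We split the noise into the times outside the bursts, the preceding burst, and the earlier bursts. For $t\in(u_j,u_j+\Delta]$ this gives
  \begin{align}\label{eq:fade}
  \begin{split}
    \E|\tilde X_t-X^n_{s_j}|^2&\leq C\Delta^{2H}+C\Delta(t-u_j)^{2H-1}+C\sum_{k\geq1}\Delta^3(k\Delta)^{2H-3}\\
    &\leq C\Delta(t-u_j)^{2H-1}.
  \end{split}
  \end{align}
  The process $Y:=X^n_{s_j+h\,\cdot}$ runs the burst of length $2$ with input $\lambda$, and $V^n_{s_j+2h}-V^n_{s_j}=\Delta V^Y_2$. By \eqref{eq:fade}, the initial curve of $Y$ differs from the constant $X^n_{s_j}$ by at most $C\Delta^H$ in $L^2(\Omega)$. Lemma~\ref{lem:basic}~(ii) thus yields
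  \begin{equation*}
    \E\big|\E_{s_j}[V^n_{s_j+2h}-V^n_{s_j}]-\Delta\,\beta_L(X^n_{s_j},\lambda)\big|\leq C\Delta^{1+H}.
  \end{equation*}
  The conditionally centered increments of $V^n$ over the bursts are orthogonal, and their total variance is at most $Cn\Delta^2$. By \eqref{eq:fade} again, $\Delta\,\beta_L(X^n_{s_j},\lambda)$ differs from $\int_{u_j}^{u_j+\Delta}\beta_L(X^n_t,\lambda)\dd t$ by at most $C(\Delta^{1+H}+h)$ in $L^1(\Omega)$. Summing over $j$ and using $nh\to0$ proves \eqref{eq:average}.

  The processes $V^n$ are uniformly bounded and equicontinuous. So the laws of $(M^n,V^n)$ are tight, and in any limit $(M,V)$ the process $M$ is a continuous martingale with $\langle M\rangle=V$. Moreover,
  \begin{equation*}
    \E\int_0^\tau\Big|X^n_t-\int_0^tK_H(t-s+\epsilon)\dd M^n_s\Big|^2\dd t\leq C\|K_H-K_H(\cdot+\epsilon)\|_{L^2([0,\tau])}^2,
  \end{equation*}
  and the same holds for $X:=\int_0^\cdot K_H(\cdot-s)\dd M_s$. By integration by parts, the regularized integral is a continuous function of $M^n$. Hence $X^n\to X$ in law in $L^2([0,\tau])$, jointly with $(M^n,V^n)$, along the subsequence considered. Now \eqref{eq:average} gives $V=\int_0^\cdot f_\lambda(X_s)\dd s$, and $\E[V^n_\tau]\to\E[V_\tau]$.
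\end{proof}

\begin{lemma}\label{lem:cells}
  \begin{enumerate}
    \item[(i)] For all $\Theta,\rho>1$ there are $\lambda_\pm>0$ with $\lambda_+>\rho\lambda_-$ and an elliptic periodic cell $\pi$ satisfying \eqref{eq:long} such that
    \begin{equation*}
      \frac{m_\pi(\lambda_+)}{m_\pi(\lambda_-)}\geq\Theta\,\frac{\lambda_+}{\lambda_-}.
    \end{equation*}
    \item[(ii)] For all $\Theta>1$ and $0<\lambda_-<\lambda_+$ there is an elliptic periodic cell $\pi$ satisfying \eqref{eq:long} such that
    \begin{equation*}
      \frac{m_\pi(\lambda_+)}{m_\pi(\lambda_-)}\geq\frac18\,\frac{\lambda_+}{\lambda_-}\quad\text{and}\quad m_\pi(\lambda_+)\geq\Theta .
    \end{equation*}
  \end{enumerate}
\end{lemma}

\begin{proof}
  We begin with a construction common to both parts. Let $e$ be as in Lemma~\ref{lem:saturation} with period $L$, and let $0<\nu_-<\nu_+$. There are arbitrarily large $\tau$ with
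  \begin{equation*}
    \gamma_e\big(\nu_+^{1/(2H)}\tau\big)\geq\tfrac12\gamma_e\big(\nu_-^{1/(2H)}\tau\big),
  \end{equation*}
  since otherwise $\gamma_e\geq1$ would tend to zero along a geometric sequence. Fix such a $\tau$ with $L^2\tau^{-2H}\leq\eta_0\nu_-/4$ and $\nu_+^{1/(2H)}\tau\geq2$. Then fix $A$ with $Q_A(\nu_+,\tau)\geq\frac12Q_\infty(\nu_+,\tau)$. Suppose that two of the functions $f_\lambda$ in one of the cases of Lemma~\ref{lem:averaging}, denoted by $f_-$ and $f_+$, satisfy
  \begin{equation}\label{eq:sandwich}
    \tfrac12\nu_-\leq f_-\leq\nu_-+A'e\quad\text{for some }A',\qquad f_+\geq\nu_++Ae .
  \end{equation}
  By Lemmas~\ref{lem:convex} and~\ref{lem:averaging}, the limit points of the corresponding mean variances of $\pi_n$ lie in $[\frac12\nu_-,Q_\infty(\nu_-,\tau)]$ and in $[\frac12Q_\infty(\nu_+,\tau),\infty)$, respectively. Fix a large $n$ and add a small positive constant to $\sqrt a$, which changes the mean variances only slightly by Lemma~\ref{lem:basic}~(ii). We obtain an elliptic $L$-periodic cell whose mean variances $m_\pm$ for the two inputs satisfy
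  \begin{equation}\label{eq:output}
    \frac{m_+}{m_-}\geq\frac18\,\frac{\nu_+}{\nu_-},\qquad m_+\geq\frac14Q_\infty(\nu_+,\tau),\qquad m_\pm\geq\frac14\nu_- .
  \end{equation}
  In particular, \eqref{eq:long} holds.

  (i) Choose $L\geq16$ with $c_0L\geq16\Theta$, and then $\lambda<1/\rho$ as in Lemma~\ref{lem:burst}~(ii). Let $e$ be as above with $e(x)=1$ whenever $\dist(x,L\Z)\geq\frac12$. We use case (b) with $f_-:=f_\lambda$ and $f_+:=f_1$. By Lemma~\ref{lem:burst}, \eqref{eq:sandwich} holds with $\nu_-:=2\lambda$ and $\nu_+:=c_0L$. The inputs are $\lambda_-:=\alpha_n\lambda$ and $\lambda_+:=\alpha_n$, so \eqref{eq:output} gives $m_+/m_-\geq\Theta/\lambda=\Theta\lambda_+/\lambda_-$.

  (ii) We use case (a) with $e:=b_L$, $f_\pm:=f_{\lambda_\pm}$ and $\nu_\pm:=\lambda_\pm/2$. The bound on the ratio is contained in \eqref{eq:output}. By Lemma~\ref{lem:burst}~(i), $m_+\geq c_0L\lambda_+/32$, which exceeds $\Theta$ for large $L$.
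\end{proof}

Combining the two cells completes the proof of Theorem~\ref{thm:fractional}.

\begin{proposition}\label{prop:rough}
  Let $H\in(0,\frac12)$ and $d=1$. For every $\rho>1$ there are pairs $\W,\W'$ with $\W\to\W'\to\W$ and $\inf W_+>\rho\sup W_-$.
\end{proposition}

\begin{proof}
  Apply Lemma~\ref{lem:cells}~(i) with $\Theta=8\cdot36^2$, and then Lemma~\ref{lem:repeat}. We obtain $\W(\lambda_-,\lambda_+)\to\W(\mu_-,\mu_+)$ with $\lambda_+>\rho\lambda_-$ and $\mu_+/\mu_-\geq8\cdot36\,\lambda_+/\lambda_-$. By Lemma~\ref{lem:cells}~(ii), applied to the inputs $\mu_\pm$, there is a cell $\pi$ with
  \begin{equation*}
    \frac{m_\pi(\mu_+)}{m_\pi(\mu_-)}\geq36\,\frac{\lambda_+}{\lambda_-}\quad\text{and}\quad\eta:=\frac{6\lambda_+}{m_\pi(\mu_+)}\leq\eta_0 .
  \end{equation*}
  Then $\frac16\eta\,m_\pi(\mu_+)=\lambda_+$ and $6\eta\,m_\pi(\mu_-)\leq\lambda_-$. Hence Lemma~\ref{lem:repeat} gives $\W(\mu_-,\mu_+)\to\W(\lambda_-,\lambda_+)$.
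\end{proof}

\section{Non-uniqueness for continuous coefficients}\label{sec:continuous}

The coefficients in Theorem~\ref{thm:fractional} are continuous in space, but not uniformly in time. We now show that for general kernels neither uniform continuity nor time-homogeneity restores uniqueness.

\begin{theorem}\label{thm:continuous}
  There are $x_0\in C^\infty([0,1])$, $K\in C^\infty([0,1]^2)$ and a uniformly continuous function $\sigma\colon\R\to[1,2]$, smooth on $\R\setminus\{0\}$, such that the one-dimensional SVE
  \begin{equation}\label{eq:continuous}
    X_t=x_0(t)+\int_0^tK(s,t)\sigma(X_s)\dd B_s,\quad t\in[0,1],
  \end{equation}
  has two weak solutions with different laws.
\end{theorem}

The kernel constructed below vanishes to infinite order at the origin. We use the following special case of \cite[Theorem~3.3]{Promel2023}: equation~\eqref{eq:intro} with $d=1$ has a weak solution if $x_0$ and $K$ are smooth, and $\sigma$ is bounded, measurable, and uniformly continuous in space uniformly in time. In particular, \eqref{eq:continuous} is covered by that existence theorem.

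\begin{proof}
  The solution will pass one bit of information from time $0$ to time $1$ through infinitely many stages. Stage $n\geq1$ occupies the time interval $(2^{-n},2^{-n+1})$, so it follows stage $n+1$.

  \emph{Step 1: the stages.} Apply Lemma~\ref{lem:test} with $H=\frac12$, $\lambda_-^n:=1$, $\lambda_+^n:=1+2^{-n}$ and $\epsilon=2^{-n-3}$. Delete the pieces with $a\equiv0$, on which a process with zero initial curve does not move. We obtain a function $\psi_n$ and finitely many pieces $P_{n,j}$. Each of them is a slot or carries a function $a_{n,j}$ with values in $[1,1+2^{-n}]$.

  Choose disjoint compact intervals $T_{n,1}<T_{n,2}<\cdots$ of positive length in stage $n$. Let $k_n$ be a smooth function supported in their union, with $\int_{T_{n,j}}k_n(s)^2\dd s=|P_{n,j}|$. Let $\chi_n$ be a smooth function, supported in $(2^{-n},2^{-n+2})$, such that
  \begin{itemize}
    \item $\chi_n=1$ on $T_{n,j}$ if $P_{n,j}$ is not a slot,
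    \item $\chi_n=1$ on $T_{n-1,j}$ if $n\geq2$ and $P_{n-1,j}$ is a slot,
    \item $\chi_n=0$ on all other intervals $T_{m,j}$.
  \end{itemize}
  We also require $\chi_1(1)=1$.

  \emph{Step 2: the data.} Let $y_n$ be a smooth function supported in stage $n$ that takes distinct constant values in $(1,2)$ on the intervals $T_{n,j}$. Set $x_0:=\sum_nc_ny_n$, where $0<c_{n+1}\leq c_n/2$ and $(c_n)$ decreases so fast that $x_0$ is smooth. Let $z_{n,j}$ be the value of $x_0$ on $T_{n,j}$. Choose $r_n>0$ such that the intervals $[z_{n,j}-2r_n,z_{n,j}+2r_n]$ are disjoint subsets of $(c_n,2c_n)$, and put $r_0:=1$. Define
  \begin{equation*}
    K(s,t):=\sum_{n\geq1}\epsilon_nk_n(s)\chi_n(t).
  \end{equation*}
  Here $\epsilon_n>0$ is so small that $K$ is smooth and that $R_n:=\min\{r_n,r_{n-1}\}/\epsilon_n$ satisfies $2R_n^{-2}\leq2^{-n-3}$. Let $\zeta\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
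  \begin{equation*}
    \sigma(x)^2:=1+\sum_{n,j}\zeta\Big(\frac{x-z_{n,j}}{r_n}\Big)f_{n,j}(x-z_{n,j}),
  \end{equation*}
  where $f_{n,j}(y):=2^{-n}\psi_{n+1}(y/\epsilon_{n+1})$ if $P_{n,j}$ is a slot, and $f_{n,j}(y):=a_{n,j}(y/\epsilon_n)-1$ otherwise. The summands have disjoint supports that accumulate only at $0$, and $0\leq f_{n,j}\leq2^{-n}$. Hence $\sigma$ has the stated properties.

  \emph{Step 3: transmission of the bit.} Fix a sign and $m\in\N$. In \eqref{eq:continuous}, replace $\sigma$ by the constant $\sqrt{\lambda^m_\pm}$ on those intervals $T_{m,j}$ for which $P_{m,j}$ is a slot. Let $X$ be a weak solution to the modified equation, written as $X_t=x_0(t)+\int_0^tK(s,t)\dd M_s$. With $Y^n_t:=\int_0^tk_n(s)\dd M_s$ we have
  \begin{equation*}
    X_t=x_0(t)+\sum_{n\geq1}\epsilon_n\chi_n(t)Y^n_t .
  \end{equation*}
  Thus, for $t\in T_{n,j}$, we have $X_t=z_{n,j}+\epsilon_{n+1}Y^{n+1}_1$ if $P_{n,j}$ is a slot, and $X_t=z_{n,j}+\epsilon_nY^n_t$ otherwise. Consider the events
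  \begin{equation*}
    F_n:=\Big\{\psi_n(Y^n_1)=\tfrac{1\pm1}{2},\ \sup_{t\leq1}|Y^n_t|<R_n\Big\}\in\F_{2^{-n+1}} .
  \end{equation*}
  Let $n<m$. On $F_{n+1}$, and until $|Y^n|$ reaches $R_n$, the process $Y^n$ satisfies on $T_{n,j}$
  \begin{equation*}
    \mathrm dY^n_t=k_n(t)\sqrt{\lambda^n_\pm}\dd B_t\quad\text{or}\quad\mathrm dY^n_t=k_n(t)\sqrt{a_{n,j}(Y^n_t)}\dd B_t,
  \end{equation*}
  according to whether $P_{n,j}$ is a slot or not. After the deterministic time change $\int_0^tk_n(s)^2\dd s$, it therefore agrees, up to this exit time, with the process that runs the $n$-th test cell with input $\lambda_\pm^n$. Since $\langle Y^n\rangle_1\leq2$, Doob's inequality bounds the conditional probability of an exit by $2R_n^{-2}$. Together with Lemma~\ref{lem:test}, this gives $\P(F_{n+1}\setminus F_n)\leq2^{-n-2}$. The modification of the equation ensures in the same way that $\P(F_m^c)\leq2^{-m-2}$. Hence $\P(F_1)\geq\frac34$. As $X_1=\epsilon_1Y^1_1$, we conclude that
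  \begin{equation}\label{eq:bit}
    \E[\psi_1(X_1/\epsilon_1)]\leq\tfrac14\ \text{ for the sign }-,\qquad\E[\psi_1(X_1/\epsilon_1)]\geq\tfrac34\ \text{ for the sign }+.
  \end{equation}

  \emph{Step 4: the limit.} The laws of $M$ are tight as $m\to\infty$, and
  \begin{equation*}
    X_t=x_0(t)+K(t,t)M_t-\int_0^t\partial_sK(s,t)M_s\dd s
  \end{equation*}
  is a continuous function of $M$. The equation was modified only on $[0,2^{-m+1}]$. Therefore, in any limit, $M$ is a continuous martingale with $\langle M\rangle=\int_0^\cdot\sigma(X_s)^2\dd s$, and $X$ is a weak solution to \eqref{eq:continuous}. The bounds \eqref{eq:bit} pass to the limit, so the two signs yield different laws.
\end{proof}

\end{document}
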